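\documentclass[10pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}\newcommand{\Cp}{\mathbb C_p}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cQ}{\mathcal Q}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cR}{\mathcal R}\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fk}{\mathfrak k}\newcommand{\fl}{\mathfrak l}
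\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fq}{\mathfrak q}
\newcommand{\fM}{\mathfrak M}\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sh}{\mathrm{Sh}}\newcommand{\la}{\mathrm{la}}\newcommand{\sm}{\mathrm{sm}}
\newcommand{\val}{\mathrm{val}}\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ext}{\mathrm{Ext}}\newcommand{\End}{\mathrm{End}}
\newcommand{\Spm}{\mathrm{Spm}}\newcommand{\Ht}{\widetilde H}

\title{Parabolicity of the local Galois image in finite slope $p$-adic families of automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Big image theorems say that the Galois representation of an eigenform, or of a $p$-adic family of eigenforms, is as large as its symmetries allow. For ordinary families of modular forms this is due to Hida \cite{Hi} and Lang \cite{La}. Conti, Iovita and Tilouine \cite{CIT} reached positive slope by means of the Sen operator, and their work was continued in \cite{Co} and \cite{CLM}. These results concern the global Galois group. The Sen operator, however, only sees the inertia group at $p$, and one may ask how large the image of inertia already is.

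For an ordinary eigenform this image lies in a Borel subgroup. Coleman and Greenberg asked whether it can lie in a torus in the absence of complex multiplication (see \cite{CWE}). For families the answer is known.

\begin{theorem}\cite{GV}
Let $p$ be odd. Let $\mathbf f$ be a primitive Hida family whose residual representation is $p$-distinguished and absolutely irreducible over $\Q(\sqrt{(-1)^{(p-1)/2}p})$. Then $\rho_{\mathbf f}$ splits at $p$ if and only if $\mathbf f$ has CM.
\end{theorem}

Hilbert modular analogues are in \cite{BGV} and \cite{Zh}. In genus two, Deo and Palvannan \cite{DP} characterize Yoshida families locally, under further hypotheses. In rank $n>2$ the question is not confined to ordinary families. The sum of two positive slope families of rank two, with their refinements interleaved, is reducible although none of its slopes vanishes. Nothing local prevents a globally irreducible family from having this shape at $p$.

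In this paper we determine the local image of families of any rank that are Steinberg at an auxiliary place. It is a parabolic subgroup, and the slopes say which one. The statement is analogous to the parabolicity theorem for $F$-isocrystals \cite{DA}.

Let $F$ be a CM field and $G$ a unitary similitude group in $n\geq2$ variables, of signature $(n-1,1)$ at one real place and definite at the others, as in Section \ref{setup}. Let $v\mid p$ be a place of $F$, with decomposition and inertia groups $G_v\supset I_v$. The extension $F_v/\Q_p$ is arbitrary. A \emph{family} is an irreducible component $\cX$ of the eigenvariety of $G$ at $v$. It carries a Galois representation $\rho$ of dimension $n$ and eigenvalues $U_1,\dots,U_{n-1}$ of the Atkin--Lehner operators at $v$. The slope of a point is the valuation of $U_1\cdots U_{n-1}$, where a uniformizer of $F_v$ has valuation $1$. Let $S$ be the set of $j$ such that $U_j$ has valuation zero on $\cX$. Let $P_S\subset\PGL_n$ be the stabilizer of a flag whose set of dimensions is $S$.

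\begin{theorem}\label{intro} \textnormal{(Theorem \ref{main})}
Assume that the residual representation of $\cX$ has large image and is generic, in the sense of \textnormal{(H1)} and \textnormal{(H2)} below. Assume that $\cX$ is Steinberg at a split place $\fl\nmid p$ and has at least one point of slope $<1$. Then the Zariski closures of $\rho(I_v)$ and of $\rho(G_v)$ in $\PGL_n$ coincide, and they are conjugate to $P_S$.
\end{theorem}

So when $S$ is empty, inertia alone has Zariski-dense image in $\PGL_n$. At the other extreme, for a Hida family, the closure is a full Borel subgroup.

The slope condition concerns one point, of arbitrary weight, and puts no bound on the slopes of the others. It holds whenever the Fredholm series of $\cX$ has nontrivial reduction to characteristic $p$, which the spectral halo conjecture predicts for every family. We do not prove that it always holds. Nor do we remove the Steinberg hypothesis, or answer the question of Coleman and Greenberg for a single form.

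Like Ghate and Vatsal, we specialize to weights where two Hodge--Tate--Sen weights meet. They generalize the weight one prime that has to be removed in \cite{CIT}. Our main tool is a classicality theorem at such weights (Theorem \ref{classicality}). It says that if an eigensystem of slope $<1$ does not occur in coherent cohomology, then the nilpotent part of the Sen operator has kernel equal to its image at the repeated weight. For the smallest singular weights, the same method applied at the prime $\ell$ below $\fl$ shows that coherent cohomology contains no Steinberg representation. For $n=2$ this is the familiar fact that weight one forms are nowhere Steinberg, used for Hida families in \cite{DG}. It follows that no two adjacent steps of the triangulation split, and this determines the image.

Classicality through the Sen operator was discovered by Pan \cite{Pan} for modular curves. It was extended to ordinary forms on $\mathrm{GSp}_4$ by Boxer, Calegari, Gee and Pilloni \cite{BCGP}; see also \cite{Ji} for Hilbert modular forms. We take from these papers the idea of cutting the cohomology of a Borel subalgebra along Bruhat cells, and we rely on the geometric Sen theory of \cite{RC}. In place of their comparison of the Sen and Cousin maps we use translation out of a wall in category $O$. Translation functors were applied to the same sheaves in \cite{QS} and \cite{LP}. The slope inequality in Theorem \ref{newton} is of the type proved in \cite{FP} and \cite{BP}.

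\section{The eigenvariety}

\subsection{The Shimura variety}\label{setup}

Let $E$ be an imaginary quadratic field, $F^+\neq\Q$ a totally real field and $F=EF^+$. Let $F'$ be the Galois closure of $F$. Consider a hermitian space of dimension $n\geq 2$ over $F$, of signature $(n-1,1)$ at one real place of $F^+$ and $(n,0)$ at the others. Let $G/\Q$ be its group of unitary similitudes with rational multiplier. The Shimura varieties $\Sh_K$ are projective of dimension $d=n-1$. They are defined over $F$, which we view inside $\overline\Q$.

Let $p$ be a prime split in $E$, and let $\overline\Q\to\Cp$ be an embedding inducing the place $v$ of $F$. It gives an embedding $\tau_0\colon F_v\to\Cp$ and decompositions
$$G(\Q_p)=\GL_n(F_v)\times G',\qquad \fg=\mathrm{Lie}\,G(\Q_p)\otimes\Cp=\gl_n\times\fg',$$
where $\gl_n$ is the factor belonging to $\tau_0$. We choose them so that the flag variety of the Hodge--Tate period map is the space $\PP$ of lines in $\Cp^n$.

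Let $B=TN$ be the upper triangular Borel subgroup of $\GL_n$, with Lie algebra $\fb$, Weyl group $W$ and simple roots $\alpha_k=e_k-e_{k+1}$. We write $\omega_i=e_1+\dots+e_i$, $\rho_0=(n-1,\dots,0)$ and $w\cdot\nu=w(\nu+\rho_0)-\rho_0$. We evaluate algebraic characters on $T(F_v)$ through $\tau_0$. Let $\varpi$ be a uniformizer of $O_v\subset F_v$, with $\val(\varpi)=1$, and put $N_0=N(O_v)$.

We call $t\in T(F_v)$ dominant if $|t_1|\leq\dots\leq|t_n|$, and strictly dominant if these inequalities are strict. For such $t$ the operator $U_t=\sum_{u\in N_0/tN_0t^{-1}}ut$ acts on $N_0$-invariants. Let $U_j$ be the operator attached to $\diag(\varpi,\dots,\varpi,1,\dots,1)$, with $j$ entries $\varpi$, and let $U=U_1\cdots U_{n-1}$.

Fix a place $\fl$ of $F$ above a prime $\ell\neq p$ split in $E$. Fix a compact open subgroup $K'\subset G'$ and a neat tame level $K^p$ whose factor at $\fl$ is an Iwahori subgroup. Let $U_\fl$ be the operator at $\fl$ attached to
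$$t_\fl=\diag(\varpi_\fl^{n-1},\varpi_\fl^{n-3},\dots,\varpi_\fl^{1-n}).$$
It acts by $1$ on the Iwahori invariants of any unramified twist of the Steinberg representation.

Let $\cH$ be the spherical Hecke algebra at the primes that split in $E$ and lie outside a suitable finite set. A place $\fq$ of $F$ above such a prime $q$ has a Hecke polynomial $Q_\fq\in\cH[X]$ of degree $n$. If $q$ splits completely in $F$, then $Q_\fq(\mathrm{Frob}_\fq)=0$ on the \'etale cohomology of $\Sh_K$ with coefficients in an algebraic local system. This is the congruence relation of \cite{We}. We fix a maximal ideal $\fM\subset\cH$ of residue characteristic $p$ and assume:
\begin{enumerate}[label=(H\arabic*)]
\item the $Q_\fq$ modulo $\fM$ are the Frobenius polynomials of a representation $\overline\rho\colon G_F\to\GL_n(\overline\F_p)$ with $\overline\rho(G_{F'})\supset\SL_n(\F_p)$, and $p\geq5$ if $n=2$;
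\item for some completely split $q$ as above and all $\fq\mid q$, no two roots of $Q_\fq$ modulo $\fM$ have ratio $q$.
\end{enumerate}
Let $\Ht^k$ be the completed cohomology of tame level $K^p$, with coefficients in a large finite extension of $\Q_p$. By (H2) and \cite{CS}, \cite{Ko}, the mod $p$ cohomology localized at $\fM$ is concentrated in degree $d$ at every level. Hence $\Ht^k_\fM=0$ for $k\neq d$. Moreover $\Ht^d_\fM$ is a direct summand of a finite sum of copies of the space of continuous functions on a compact open subgroup of $G(\Q_p)$.

\subsection{Adapted pairs and families}\label{families}

The weight space $\cW$ parametrizes the continuous characters of $T(O_v)$. The eigenvariety is the reduced rigid space of finite slope eigensystems of $\cH$, $U_1,\dots,U_n$ and $U_\fl$ on the weight spaces
$$(\Ht^{d,\la}_\fM)^{N_0\times K'}[\kappa],\qquad\kappa\in\cW.$$
We recall two standard facts (\cite{Em}, \cite{Ch}, \cite[Ch. 7]{BC}, \cite{BHS}).

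\begin{enumerate}[label=(E\arabic*)]
\item Let $\kappa$ be a locally algebraic weight and $h\geq0$ a rational number. There is a connected affinoid neighbourhood $\Omega$ of $\kappa$ over which the slope $\leq h$ parts of these spaces are the fibres of a finite projective module $H$, with commuting Hecke and Galois actions. The fibres are classical at a Zariski-dense set of weights. The $O(\Omega)$-subalgebra $\T\subset\End(H)$ generated by $\cH$ and the $U_j$ is reduced, and each of its irreducible components surjects onto $\Omega$.
\item The map $(\kappa,U^{-1})$ sends an irreducible component of the eigenvariety onto the zero locus of a Fredholm series $1+\sum c_kX^k$ over a connected component of $\cW$. The functions $c_k$ are bounded by $1$.
\end{enumerate}

\begin{definition}
A family is an irreducible component $\cX$ of the eigenvariety. It is Steinberg at $\fl$ if $U_\fl=1$ on $\cX$.
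\end{definition}

\subsection{Galois representations and triangulations}

Classical points carry Galois representations that satisfy local-global compatibility at $v$ (\cite{Sh}, \cite[Th. 2.1.1]{BLGGT}). As $\overline\rho$ is irreducible, they interpolate to a representation $\rho$ on a free module $V$ of rank $n$ over the eigenvariety, and also over each $\T$. Its Frobenius polynomials are the $Q_\fq$. There are characters $\delta_1,\dots,\delta_n$ of $F_v^\times$ over the same spaces, whose restrictions to an open subgroup of $O_v^\times$ depend only on the weight, such that
\begin{equation}\label{param}
(\delta_k/\delta_{k+1})|_{O_v^\times}=(\kappa\circ\alpha_k^\vee)\cdot N_{F_v/\Q_p},\qquad \val\big(\delta_1\cdots\delta_j(\varpi)\big)=\val(U_j).
\end{equation}
At a Zariski-dense set of classical points $y$, the $(\varphi,\Gamma)$-module $D_y$ of $V_y|_{G_v}$ has a triangulation with successive quotients $\cR(\delta_{1,y}),\dots,\cR(\delta_{n,y})$ (\cite{BC}, \cite{BHS}). Depending on duality conventions, the indices on the right of \eqref{param} may have to be reversed. Our arguments treat all simple roots alike, so we suppress this.

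For $J\subset\{1,\dots,n\}$ put $\delta_J=\prod_{k\in J}\delta_k$, and put $\delta_{\leq j}=\delta_1\cdots\delta_j$. A character $\prod_\tau\tau^{a_\tau}$, where $\tau$ runs over the embeddings of a $p$-adic field and the $a_\tau$ are integers, is called algebraic. The space $\Hom(\cR(\delta),\cR(\delta'))$ is a line if $\delta/\delta'$ is algebraic with all $a_\tau\geq0$, and it is zero otherwise.

We use the following results of \cite[Th. 4.4.3, 4.4.5 and 6.3.13]{KPX}. The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex in degrees $[0,2]$, compatible with base change. Hence $\Hom(\cR(\delta_{\leq j,y}),\wedge^jD_y)\neq0$ at every point $y$. Moreover every $D_y$ has a triangulation whose parameters $\delta'_k$ differ from the $\delta_{k,y}$ by algebraic characters. By density, the Sen weights of $V$ at an embedding $\tau$ are the weights $s_{k,\tau}$ of the $\delta_k$. We write $s_k=s_{k,\tau_0}$.

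Let $L/F_v$ be finite. We say that $y$ is \emph{regular over $L$} if $(\delta_{J,y}/\delta_{J',y})\circ N_{L/F_v}$ is not algebraic for any two distinct sets $J,J'$ of the same cardinality.

\begin{lemma}\label{tri}
Let $y$ be regular over $F_v$ and of slope $<1$. Then $D_y$ has a triangulation with parameters $\delta_{1,y},\dots,\delta_{n,y}$. For each $j$, the space $\Hom(\cR(\delta_{\leq j,y}),\wedge^jD_y)$ is spanned by one map, whose image is saturated.
\end{lemma}

\begin{proof}
The module $\wedge^jD_y$ is filtered by the $\cR(\delta'_J)$, beginning with $\cR(\delta'_{\leq j})$. By regularity every map from $\cR(\delta_{\leq j,y})$ lands in this first step. Thus $\delta_{\leq j,y}=\delta'_{\leq j}\prod\tau^{a_\tau}$ with $a_\tau\geq0$. Since $\wedge^jD_y$ is \'etale, $\val\,\delta'_{\leq j}(\varpi)\geq0$. By \eqref{param} we get $\sum a_\tau<1$, so all $a_\tau$ vanish.
\end{proof}

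\section{Geometric Sen theory}\label{geom}

In this section $p$ is any prime split in $E$, and the ideal $\fM$ plays no role.

\subsection{Locally analytic functions}

Let $X$ be the Shimura variety over $\Cp$ of infinite level at $p$, and let $\pi\colon X\to\PP$ be the Hodge--Tate period map. Let $\cO$ be the sheaf, on the spectral space $|X|$, of locally analytic sections of the completed structure sheaf $\widehat\cO$. We pull back subsets and sheaves from $\PP$ without mentioning $\pi$. Let $\cL$ and $\cQ$ be the tautological subbundle and quotient bundle on $\PP$. A \emph{Levi bundle} is a bundle attached to an algebraic representation of $\GL(\cQ)\times\GL(\cL)$. Let $\fn\subset O_\PP\otimes\gl_n$ be the bundle of nilradicals of the stabilizers, and let $\fm=\gl(\cQ)\times\gl(\cL)$.

The first three facts below are proved in \cite[Sec. 6 and 7]{RC}. The fourth is in \cite[Sec. 2]{CS} and \cite[Prop. 3.23]{Sch}.
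\begin{enumerate}[label=(F\arabic*)]
\item The higher locally analytic vectors of $\widehat\cO$ vanish locally. So for a quasi-compact open $D\subset X$ and a $\GL_n$-equivariant bundle $\cE$,
$$R\Gamma(D,\cO\otimes\cE)=\varinjlim_K R\Gamma_{\text{pro\'et}}\big(D/K,\ \widehat\cO\otimes\cE\,\widehat\otimes\, C^{\rm an}(K)\big),$$
where $K$ runs over small open subgroups of $G(\Q_p)$. Also $H^k(X,\cO)=(\Ht^k\widehat\otimes\Cp)^\la$.
\item The bundle $\fn$ acts by zero on $\cO$. Hence $\fm$ acts $O_\PP$-linearly on $\cO$.
\item The Sen operator of $(\Ht^k\widehat\otimes\Cp)^\la$ is the action of $\pm\mathrm{id}_\cL\in\fm$ plus a central element of $\fg$.
\item The pullback of a Levi bundle $\cE$ is an automorphic vector bundle tensored with $\widehat\cO$. Its $q$-th direct image from the pro-\'etale to the \'etale site is this automorphic bundle tensored with $\Omega^q$. We write $\cE^\sm$ for the direct limit over the levels at $p$ of the automorphic bundle.
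\end{enumerate}

The centre of the enveloping algebra of $\fm$ is $Z=\Cp[z_1,\dots,z_n]^{S_{n-1}}$. We normalize it to act on the representation of highest weight $\nu$ by evaluation at $\nu+\rho_0$. Then $\theta=z_n$ is the element $\mathrm{id}_\cL$. The ring $Z$ acts on $\cO$ and commutes with $\fg$, with $G(\Q_p)$ and with the Hecke operators away from $p$.

For a Levi bundle $\cE$ there is a second, \emph{diagonal}, action $\Delta$ of $Z$ on $\cO\otimes\cE$. By (F2), the centre $\Cp[z]^{S_n}\subset Z$ of $U(\gl_n)$ acts on $\cO\otimes\cE$ through $\Delta$. The two actions satisfy Kostant's relation (see \cite[Sec. 2]{BG}):
\begin{equation}\label{kostant}
\prod_\eta\big(\Delta(f)-f(z+\eta)\big)=0\qquad(f\in Z),
\end{equation}
where $\eta$ runs over the weights of $\cE$. We call $\|z\|^2=\sum z_k^2$ the Casimir element.

Fix an index $i$ and an integral weight $\lambda$ on exactly one wall:
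$$\lambda+\rho_0=(l_1,\dots,l_n),\qquad l_1>\dots>l_i=l_{i+1}>\dots>l_n.$$
Put $c=l_i$, and let $\xi$ be the maximal ideal of $Z$ at $(l_1,\dots,l_i,l_{i+2},\dots,l_n;c)$. It is the infinitesimal character of a unique irreducible Levi bundle. Let $\cV_\lambda$ be the dual of this bundle. The corresponding automorphic bundle is defined over $\overline\Q$ and does not depend on $p$. We write $H^*(\Sh,\cV_\lambda)$ for its cohomology, in the limit over the levels at $p$.

Let $\fh=\fb\times\fg'$. We write $C(-,-)$ for Chevalley--Eilenberg complexes. We work in the category $O$ of $\gl_n$ with integral weights, and let $\fg'$ act trivially on its objects. For the Verma module $M(\nu)$ we have $R\Hom_\fg(M(\nu),\cF)=C(\fh,\cF\otimes\nu^{-1})$. Its simple quotient is denoted $L(\nu)$.

Two kinds of complexes of sheaves occur below. The first is $R\Hom_\fg(M,\cO\otimes\cE)$, for a bounded complex $M$ in $O$. The second is the Chevalley--Eilenberg complex of $\fh$, of $\fg$, or of a quotient of the corresponding Lie algebroid. Its coefficients are $\cO$ tensored with a $B$-equivariant coherent sheaf, possibly restricted to a Bruhat cell and extended by zero.

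\begin{lemma}\label{smooth}
The group $B(F_v)\times G'$ acts smoothly on the hypercohomology of these complexes.
\end{lemma}

\begin{proof}
In the first case, resolve $M$ by modules $U(\fg)\otimes M_k$, where the $M_k$ are finite-dimensional algebraic representations of the group. Then in both cases the local sections of each term are locally analytic vectors. An element $Y$ of the Lie algebra of the group acts by zero on hypercohomology: this is a general property of $\Ext$ groups in the first case and Cartan's formula in the second. A class is represented by a cocycle $f$ consisting of finitely many local sections on a hypercovering by quasi-compact opens. For all $Y$ near $0$, the series $f'=\sum_{k\geq1}Y^{k-1}f/k!$ converges to a cocycle, and $\exp(Y)f-f=Yf'$.
\end{proof}

Fix a smooth character $\psi$ of $T(O_v)$, a strictly dominant $t$, and $a\in\Cp^\times$. For a complex $\cK$ as above put
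$$J^q(\cK)=\big(H^q(X,\cK)^{N_0\times K'}[\psi]\big)_\xi,\qquad \Psi^q(M,\cE)=J^q\big(R\Hom_\fg(M,\cO\otimes\cE)\big).$$
The localization at $\xi$ refers to the action of $Z$ on $\cO$. We omit $\cE$ when it is trivial. By Lemma \ref{smooth}, both functors turn short exact sequences into long ones. We call $\cK$, or the pair $(M,\cE)$, \emph{negligible} if $U_t-a$ is bijective on all these groups. If two terms of a short exact sequence are negligible, so is the third.

\subsection{Slopes on a Bruhat cell}

Let $x_1,\dots,x_n$ be the coordinates on $\PP$. Fix $j$ and put $y_k=x_k/x_j$. The $B$-orbit of the $j$-th coordinate point $o_j$ is $Y=\{x_j\neq0,\ y_k=0\text{ for }k>j\}$. For a sheaf $\cF$ on $X$, let $\cF_Y$ be its restriction to $Y$ as a sheaf of groups, extended by zero.

\begin{lemma}\label{slope}
Let $\cE$ be a $\GL_n$-equivariant bundle and $\nu$ a weight. Suppose that $|\eta(t)|<|a\,\nu(t)|$ for all weights $\eta$ of the fibre of $\cE$ at $o_j$. Then $C(\fh,(\cO\otimes\cE\otimes\nu^{-1})_Y)$ is negligible.
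\end{lemma}

\begin{proof}
For positive integers $R$ and $m$ let
$$D=\{|y_k|\leq|p|^{-R}\text{ for }k<j,\quad |y_k|\leq|p|^m\text{ for }k>j\}.$$
Let $\Sigma\subset D$ be the closed subset where the inequalities for $k<j$ are all strict. Both $D$ and $D\setminus\Sigma$ are quasi-compact. By excision and the continuity of cohomology on spectral spaces,
$$R\Gamma(X,\cF_Y)=\varinjlim_R\varinjlim_m R\Gamma_\Sigma(D,\cF).$$

Let $K(r)\subset G(\Q_p)$ be the principal congruence subgroup of level $p^r$, and let $K_r=N_0K(r)$. For large $r$ this group stabilizes $D$ and $\Sigma$. Let $A_r$ be the Banach space of rigid analytic functions on $K(r)$ on which $\fh$ acts, by right derivations, through $\nu$. Left translation by $K(r)$ and conjugation by $N_0$ define an isometric action of $K_r$ on $A_r$.

The complex $C(\fh,C^{\rm an}(K(r))\otimes\nu^{-1})$ is a relative de Rham complex. By the Poincar\'e lemma it is a resolution of $A_r$ in the limit over $r$, with continuous homotopies. So (F1) identifies the $N_0$-invariants of $H^q(\fh,R\Gamma_\Sigma(D,\cO\otimes\cE\otimes\nu^{-1}))$ with
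\begin{equation}\label{banach}
\varinjlim_r H^q_\Sigma\big(D/K_r,\ \widehat\cO\otimes\cE\,\widehat\otimes\,A_r\big).
\end{equation}

The element $t$ shrinks the $y_k$ with $k<j$ and enlarges those with $k>j$. It also enlarges the lower unipotent part of $K(r)$, on which the functions in $A_r$ are determined. Therefore $U_t$ acts on each term of \eqref{banach} as the following composite: transport by $t$; restriction to $D\cap tD$ and to $K_r\cap tK_rt^{-1}$; restriction of the coefficients to $A_r$; extension by zero to $D$; corestriction to $K_r$.

Now use the lattices given by $\widehat\cO^+$, by the unit ball of $A_r$ and by a $\GL_n(O_{\Cp})$-equivariant model of $\cE$. All steps but the first preserve them. On $D$, the lattice in $\cE$ is commensurable with the one given by a $T$-equivariant trivialization over $\{x_j\neq0\}$. So the first step has norm at most $C\max_\eta|\eta(t)/\nu(t)|$, with $C$ independent of $t$ and $r$.

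Apply this to $t^k$ with $k$ large. Then $a^{-k}U_t^k$ is $p$ times an endomorphism of the integral cohomology complex. That complex is derived $p$-complete, so $1-a^{-k}U_t^k$ is invertible on it. Hence $U_t-a$ is bijective on \eqref{banach}, and so on its limit over $m$ and $R$.
\end{proof}

Let $\mathcal I$ be the ideal generated by the $y_k$ with $k>j$, and put $\overline\cO=(\cO/\mathcal I\cO)_Y$.

\begin{lemma}\label{formal}
Let $\cE$ be a Levi bundle and $\nu$ a weight.
\begin{enumerate}
\item If $|a\,\nu(t)|>1$, then $C(\fh,\overline\cO\otimes\nu^{-1})$ is negligible.
\item For large $m$, the complex $C(\fh,(\mathcal I^m\cO\otimes\cE\otimes\nu^{-1})_Y)$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the $y_k$, $k>j$, form a regular sequence in the stalks of $\cO$ over $Y$. There are commuting elements $\partial_k\in\gl_n$ with $\partial_ky_k=1$ and $\partial_ky_{k'}=0$ for $k'\neq k$. For a germ $f$, the analytic norms of $\partial_k^rf/r!$ grow at most exponentially in $r$. The analytic norm of $y_k$ tends to zero as the neighbourhood and the group shrink. So the series $h_kf=\sum_{r\geq1}(-y_k)^{r-1}\partial_k^rf/r!$ converges. The operator $h_k$ commutes with $y_{k'}$ for $k'\neq k$, and $h_k(y_kf)=f$. This proves regularity.

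Let $W_j$ be the $B$-module spanned by the $x_k$ with $k>j$. The Koszul complex, with terms $\wedge^rW_j\otimes\cL^r$, therefore gives a resolution of $\overline\cO$. Likewise the complex of \cite{BE} gives a finite resolution of $\mathcal I^m\cO$ along $Y$. Its terms have the form $W'\otimes\cL^r$, where $r\geq m$ and $W'$ is a direct summand of $W_j^{\otimes r}$.

The weights of $W_j\otimes\cL$ at $o_j$ are the positive roots $e_j-e_k$, $k>j$, and these have absolute value $<1$ on $t$. Filtering the $B$-modules by characters, we deduce both claims from Lemma \ref{slope}.
\end{proof}

\subsection{The cohomology of Verma modules}

Let $\mu=\lambda+\omega_i$, a dominant weight, and let $s\in W$ be the reflection in $\alpha_i$. Then $s\cdot\mu=\mu-\alpha_i$. For a weight $\eta$ of $\wedge^i\Cp^n$ we have
\begin{equation}\label{weights}
\lambda+\eta\in W\cdot\mu\iff\eta\in\{\omega_i,s\omega_i\}\iff\lambda+\eta\in\{\mu,s\cdot\mu\}.
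\end{equation}
Indeed, the equality $\|\lambda+\rho_0+\eta\|=\|\mu+\rho_0\|$ says that $\eta$ selects $i$ largest entries of $\lambda+\rho_0$.

\begin{proposition}\label{verma}
\begin{enumerate}[leftmargin=*]
\item If $|a\,\lambda(t)|>1$, then $(M,\cE)$ is negligible for every $M$ in $O$ and every Levi bundle $\cE$.
\item If $|a\,\nu(t)|>1$ for all $\nu\in W\cdot\lambda$ other than $\lambda$, then $(L(w\cdot\mu),\wedge^i\cQ)$ is negligible for all $w\notin\{1,s\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a cell $Y$. The Lie algebroid $\fa=O_Y\otimes\fh$ contains the abelian ideal $\fk=\fa\cap\fn$. The weights of $\fk$ at $o_j$ are the roots $e_j-e_k$ with $k>j$. Let $\beta$ be their sum. By (F2), $\fk$ acts trivially on $\overline\cO\otimes\cE$ and on its twists by characters. We may therefore define
$$\Phi(\nu,\cE)=C\big(\fa/\fk,\ \overline\cO\otimes\cE\otimes(\nu+\beta)^{-1}\big).$$
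We write $\Phi(\nu)$ when $\cE$ is trivial. A $B$-equivariant bundle on $Y$ is filtered by twists of $O_Y$ by the weights of its fibre at $o_j$. The complexes $\Phi$ have three properties.

(a) The complex $C(\fh,\overline\cO\otimes\cE\otimes\nu^{-1})$ is filtered by shifts of the $\Phi(\nu-\beta',\cE)$, where $\beta'$ runs over the sums of subsets of the weights of $\fk$. To see this, filter cochains by their degree in $\fk$, and then filter $\wedge^q\fk^\vee$ by lines.

(b) The diagonal action of $Z$ on the cohomology of $\Phi(\nu,\cE)$ has a single generalized character. It is obtained from $\nu+\rho_0$ by moving the $j$-th entry to the end. Indeed, the stabilizers of the points of $Y$ in $\fb$ form an ideal of $\fa/\fk$, which is a bundle of Borel subalgebras of $\fm$. The cohomology of this ideal consists of $\Ext$ groups from the Verma module of $\fm$ of highest weight $\nu+\beta$. That module has the stated character, and we conclude by the Hochschild--Serre spectral sequence.

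(c) The complex $\Phi(\nu,\cE)$ is filtered by the $\Phi(\nu-\eta)$, where $\eta$ runs over the weights of $\cE$ at $o_j$.

By (b), $J^*(\Phi(\nu))=0$ unless $\nu$ lies in the finite set $W\cdot\lambda$. We claim that $\Phi(\nu)$ is also negligible whenever $|a\,\nu(t)|>1$. Otherwise take a counterexample $\nu$ that is minimal for the dominance order. All smaller weights satisfy the same inequality. So (a) and Lemma \ref{formal}(1) show that $\Phi(\nu)$ is negligible after all.

Consider now $(M(\nu_1),\cE)$ for some weight $\nu_1$. Filter by cells, then by powers of $\mathcal I$, and apply Lemma \ref{formal}(2) and (a). Up to negligible pieces we obtain finitely many $\Phi(\nu,\cE)$, all with $\nu\leq\nu_1$.

In case (1) they are all negligible by (c), because every element of $W\cdot\lambda$ is $\leq\lambda$. Verma modules generate the bounded derived category of $O$, so (1) follows.

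In case (2) take $\nu_1=w\cdot\mu$ with $w\notin\{1,s\}$. Localize further at the central character of $M(\nu_1)$, for the diagonal action of $\Cp[z]^{S_n}$. This does not change $\Psi^*(M(\nu_1),\cE)$. By (b) it removes the pieces with $\nu\notin W\cdot\mu$ and leaves the others unchanged. By (c), a remaining piece is negligible unless $\nu=\lambda+\eta$ for a weight $\eta$ of $\wedge^i\Cp^n$. By \eqref{weights} this would give $w\cdot\mu\geq\nu\geq\mu-\alpha_i$, which is false. So $(M(w\cdot\mu),\cE)$ is negligible.

The composition factors of $M(w\cdot\mu)$ other than its simple quotient are modules $L(w'\cdot\mu)$ of smaller highest weight, again with $w'\notin\{1,s\}$. So (2) follows by induction.
\end{proof}

\subsection{Coherent cohomology}

\begin{lemma}\label{coherent}
Let $M$ be a finite-dimensional object of $O$ and $\cE$ a Levi bundle. After localization at $\xi$, the complex $R\Hom_\fg(M,\cO\otimes\cE)$ is a finite successive extension of shifts of $\cV_\lambda^\sm$. For $M$ trivial and $\cE=\cV_\lambda$, it is $\cV_\lambda^\sm$.
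\end{lemma}

\begin{proof}
For a Levi bundle $\cF$ put $\cK(\cF)=C((O_\PP\otimes\fg)/\fn,\cO\otimes\cF)$. Its sheaf $H^0$ is $\cF^\sm$. As in (a) above, $C(\fg,\cO\otimes\cF)$ is filtered by the $\cK(\cF\otimes\wedge^q\fn^\vee)[-q]$. Suppose that $\cF$ is irreducible. Since $H^*(\fm,\cO\otimes\cF)=\Ext^*_\fm(\cF^\vee,\cO)$, the ring $Z$ acts on the cohomology of $\cK(\cF)$ through the generalized character of $\cF^\vee$.

In particular $\theta$ separates the pieces of the filtration. So the sheaf $H^q(\fg,\cO\otimes\cF)$ is the direct sum of their contributions. By (F1), the Poincar\'e lemma and (F4), this sheaf is $\cF^\sm\otimes\Omega^q$. The summand $(\cF\otimes\wedge^q\fn^\vee)^\sm$ is locally free of the same rank, so the other summands vanish. Thus $\cK(\cF)$ is a resolution of $\cF^\sm$. It survives localization at $\xi$ exactly when $\cF=\cV_\lambda$. Finally, $M^\vee\otimes\cE$ is filtered by Levi bundles.
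\end{proof}

\begin{theorem}\label{newton}
For $t$ strictly dominant, every eigenvalue $a$ of $U_t$ on $H^*(\Sh,\cV_\lambda)^{N_0}$ satisfies $|a\,\lambda(t)|\leq1$.
\end{theorem}

\begin{proof}
Combine Lemma \ref{coherent} with Proposition \ref{verma}(1), for all choices of $\psi$ and $K'$.
\end{proof}

\begin{corollary}\label{nosteinberg}
Let $\lambda=-\omega_i$. Then $1$ is not an eigenvalue of $U_\fl$ on $H^*(\Sh,\cV_\lambda)$.
\end{corollary}

\begin{proof}
The statement concerns vector spaces over $\overline\Q$. We may therefore apply Theorem \ref{newton} with $(\ell,\fl)$ in place of $(p,v)$. It remains to note that $|\lambda(t_\fl)|_\ell=|\varpi_\fl|_\ell^{-i(n-i)}>1$.
\end{proof}

\section{The Sen operator in singular weight}

\subsection{Translation out of the wall}

From now on $\cE=\wedge^i\cQ$. Let $P$ be the direct summand of $M(\lambda)\otimes\wedge^i\Cp^n$ with the generalized central character of $L(\mu)$. By \eqref{weights} there is an exact sequence
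$$0\to M(\mu)\to P\to M(s\cdot\mu)\to0.$$
Let $\epsilon$ be the endomorphism of $P$ given by the Casimir element minus $\|\mu+\rho_0\|^2$. It factors through a map $M(s\cdot\mu)\to M(\mu)$.

This map is nonzero. Indeed, let $m$ generate $M(\lambda)$, let $u$ and $u'$ be vectors of weights $\omega_i$ and $s\omega_i$, and let $f$ be a root vector for $-\alpha_i$. Then $\epsilon(m\otimes u')$ is a nonzero multiple of $f(m\otimes u)$. A nonzero map of Verma modules is injective, so
\begin{equation}\label{tate}
\epsilon^2=0,\qquad \ker\epsilon/\mathrm{im}\,\epsilon=M(\mu)/M(s\cdot\mu).
\end{equation}
The composition factors of this quotient are $L(\mu)$ and modules $L(w\cdot\mu)$ with $w\notin\{1,s\}$.

\begin{proposition}\label{translation}
There is a Hecke-equivariant isomorphism $\Psi^q(M(\lambda))\cong\Psi^q(P,\cE)$ under which $\epsilon$ corresponds to $-2(\theta-c)$.
\end{proposition}

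\begin{proof}
Let $\xi'=\xi+\omega_i=(l_1+1,\dots,l_i+1,l_{i+2},\dots,l_n;c)$. Among the points $\xi+\eta$, for $\eta$ a weight of $\cE$, it is the only one of norm $\|\mu+\rho_0\|$. Let $\cF$ be the localization of $\cO_\xi\otimes\cE$ at $\xi'$ for the diagonal action. By \eqref{kostant}, this second localization does not change $\Ext$ groups from $P$. It kills those from the other summands of $M(\lambda)\otimes\wedge^i\Cp^n$. So $\Psi^*(P,\cE)$ is computed by
$$R\Hom_\fg\big(M(\lambda),\ \cF\otimes(\wedge^i\Cp^n)^\vee\big).$$

The bundle $O_\PP\otimes(\wedge^i\Cp^n)^\vee$ contains $\cE^\vee$, and the quotient is dual to $\cL\otimes\wedge^{i-1}\cQ$. A weight $\eta$ of the latter bundle involves the last entry of $\xi'$, which is not among the $i$ largest. Hence $\|\xi'-\eta\|\neq\|\lambda+\rho_0\|$. By \eqref{kostant}, applied to $\cF$ and the Casimir element, the quotient contributes nothing. We are left with $\cF\otimes\cE^\vee$. On its $\Ext$ groups from $M(\lambda)$, the total diagonal action of $\theta$ has generalized eigenvalue $c$. So we may localize this sheaf at $\xi$ for the total diagonal action of $Z$.

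We claim that the natural map
$$\cO_\xi\to\big((\cO_\xi\otimes\cE)_{\xi'}\otimes\cE^\vee\big)_\xi$$
induces isomorphisms on $\Ext$ groups from $M(\lambda)$. Both sides are exact functors of the $\fm$-module $\cO$. The characters $\xi$ and $\xi'$ are regular and dominant for $\fm$. By the translation principle \cite[Th. 4.1]{BG}, the map is an isomorphism when $\cO$ is replaced by any $\fm$-module killed by $\xi$. This applies to the cohomology sheaves of the Koszul complex of $\xi$ on $\cO$. Hence the Koszul complex of $\xi$ on the cone of our map is acyclic. By \eqref{kostant}, the $\Ext$ groups from $M(\lambda)$ to the cone are killed by a power of $\xi$. So they vanish, which proves the claim and gives a $Z$-linear isomorphism.

The first $n-1$ entries of $\xi$ are distinct, so the $z_k$ define elements of the completion of $Z$ at $\xi$. In the relation \eqref{kostant} for the Casimir element, all factors but one are invertible on $\Psi^q(P,\cE)$. Hence the Casimir element acts by $\|z\|^2+2(z_1+\dots+z_i)+i$. On $\Psi^q(M(\lambda))$ we have $\prod(X-z_k)=\prod(X-l_k)$. It follows that $\|z\|^2$ is constant, that $z_k=l_k$ for $k<i$, and that $z_i+z_n=2c$. This gives $\epsilon=-2(\theta-c)$.
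\end{proof}

\subsection{A classicality theorem}

Let $x$ be a point of the eigenvariety of weight $\lambda\psi$. Let $H_x$ be the generalized eigenspace for $x$ in $(\Ht^{d,\la}_\fM)^{N_0\times K'}[\lambda\psi]$. Let $\Theta$ be the Sen operator on $H_x\otimes\Cp$ at the embedding $\tau_0$.

\begin{theorem}\label{classicality}
Suppose that $x$ has slope $<1$. Then $\Theta$ is killed by a polynomial of degree $n$ with one double root $s_x$ and $n-2$ simple roots. Moreover, at least one of the following holds.
\begin{enumerate}
\item The eigenvalues of $x$ for $\cH$ and $U_\fl$ occur in $H^*(\Sh,\cV_\lambda)$.
\item On the generalized eigenspace for $s_x$, the kernel of $\Theta-s_x$ equals its image.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $t=\diag(\varpi^{n-1},\dots,\varpi,1)$ and $a=U(x)/\lambda(t)$. For $\nu\in W\cdot\lambda$ other than $\lambda$, the difference $\lambda-\nu$ is a nonzero sum of positive roots. So $|a\,\nu(t)|\geq|U(x)/\varpi|>1$, and Proposition \ref{verma}(2) applies.

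Call a Hecke module \emph{finite at $a$} if it is the direct sum of a finite-dimensional module on which $U_t-a$ is nilpotent and a module on which $U_t-a$ is bijective. This class is stable under kernels, cokernels and extensions. On it, the functor $(-)_x$ taking the generalized eigenspace for $x$ is exact. Here the eigenvalues at $v$ are twisted by $\lambda^{-1}$.

By (F1), the Poincar\'e lemma and the primitive comparison theorem, $\Psi^q(M(\lambda))$ is a direct summand of the overconvergent cohomology $\varinjlim_rH^q(\Sh_{K^pK_r},A_r)^{K'}[\psi]$. This has slope decompositions, because $U_t$ acts compactly on the complexes computing it \cite{Ur}. So $\Psi^q(M(\lambda))$ is finite at $a$.

By the structure of $\Ht_\fM$ recalled in Section \ref{setup}, its locally analytic vectors have no higher $\fh$-cohomology. Therefore $\Psi^q(M(\lambda))_x=0$ for $q\neq d$.

Next, $H_x\otimes\Cp$ is killed by $\fg'$. Indeed, at an embedding $\tau\neq\tau_0$ of $F_v$ its vectors have highest weight $0$. A negative simple root vector at $\tau$ sends them to $N_0$-invariant vectors of slope $\val\,U(x)-1<0$, and such vectors vanish. It follows that $\Psi^d(M(\lambda))_x$ is the generalized eigenspace for $\theta=c$ in $H_x\otimes\Cp$. Since $\prod(\theta-l_k)=0$ on $H_x\otimes\Cp$, the first claim follows from (F3), with $\Theta-s_x=\pm(\theta-c)$.

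Suppose that (1) fails. The group $H^*(\Sh,\cV_\lambda)$ is an admissible representation of $G(\Q_p)$, so $J^*(\cV_\lambda^\sm)$ is finite at $a$. By Lemma \ref{coherent}, $\Psi^*(L(\mu),\cE)$ is finite at $a$ and has zero $x$-part. By Proposition \ref{verma}(2), the same holds with $L(\mu)$ replaced by the module $Q=\ker\epsilon/\mathrm{im}\,\epsilon$ of \eqref{tate}.

Consider a long finite complex $P^\bullet=[P\to P\to\dots\to P]$, with all differentials equal to $\epsilon$. All its cohomology modules but the first and the last are equal to $Q$. The functors $\Psi^q$ vanish on $O$ outside a fixed bounded range of $q$. So if $P^\bullet$ is long enough, $\Psi^*(P^\bullet,\cE)_x$ vanishes in the degrees near the middle.

On the other hand, $\Psi^*(P,\cE)_x$ is concentrated in degree $d$, by Proposition \ref{translation}. So in those degrees $\Psi^*(P^\bullet,\cE)_x$ is the quotient $\ker\epsilon/\mathrm{im}\,\epsilon$ computed on $\Psi^d(P,\cE)_x$. By Proposition \ref{translation} again, (2) holds.
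\end{proof}

\section{The image of inertia in a finite slope family}

\subsection{The Galois action on cohomology}

On an irreducible component of the eigenvariety, or of $\Spm\,\T$, we view $\rho$ as a representation over an algebraic closure of the field of fractions of the ring of functions. Zariski closures are taken over this field.

\begin{lemma}\label{torus}
On every such component, the Zariski closure of $\rho(I_v)$ in $\PGL_n$ contains a maximal torus.
\end{lemma}

\begin{proof}
Choose a point $y$ at which the $s_k-s_{k+1}$ are linearly independent over $\Q$. By Sen's theorem \cite{Sen}, the Sen operator at $y$ lies in the Lie algebra of the closure of $\rho_y(I_v)$. So this closure has rank $n-1$ in $\PGL_n$. By Baire's theorem there is $g\in I_v$ such that the ratios of the eigenvalues of $\rho_y(g)$ generate a group of rank $n-1$. The same then holds for $\rho(g)$.
\end{proof}

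A connected subgroup of $\PGL_n$ containing a maximal torus is determined by its roots, and these define a preorder on $\{1,\dots,n\}$. Such a group has finitely many invariant subspaces and is their common stabilizer.

The next lemma follows an argument of Nekov\'a\v r \cite{Ne}.

\begin{lemma}\label{typic}
For $H$ and $\T$ as in \textnormal{(E1)}, there is a $\T[U_\fl]$-module $H'$ such that $H\cong V\otimes_\T H'$ as representations of $G_{F'}$.
\end{lemma}

\begin{proof}
By (H1) the map $\T[G_{F'}]\to\End_\T(V)$ is surjective. By Morita equivalence it suffices to show that its kernel kills $H$. The ring $\T$ is reduced and $H$ is torsion-free over $O(\Omega)$. So we may work at a geometric generic point of $\T$, where we must show that $H$ is a sum of copies of $V$.

The closure $R$ of $\rho(G_{F'})$ in $\GL_n$ is irreducible, hence reductive. By Lemma \ref{torus} its identity component is a Levi subgroup, up to scalars. If this Levi subgroup were proper, $\overline\rho|_{G_{F'}}$ would be induced from a proper subgroup of index at most $n$. This contradicts (H1), as $\SL_n(\F_p)$ is irreducible and has no such subgroup. So $R\supset\SL_n$.

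Let $R'$ be the closure of the image of $G_{F'}$ in $R\times\GL(H)$. By the congruence relation, the density of classical weights and Chebotarev's theorem, every element of $R'$ satisfies on $H$ its characteristic polynomial on $V$. So the kernel $R_u$ of $R'\to R$ is unipotent, and $R'=R_u\rtimes R$. The weights of $R$ on $H$ are among those on $V$, so $H$ is a sum of copies of $V$ as a representation of $R$.

Thus $\mathrm{Lie}\,R_u\subset\End(H)$ is a sum of trivial and adjoint representations. If it were nonzero, a regular semisimple $r\in R$ would commute with some $u\neq1$ in $R_u$. But $ur$ satisfies a separable polynomial, so $u=1$. Hence $R_u$ is trivial.
\end{proof}

\subsection{Points of singular weight}

Let $\cX$ be a family that is Steinberg at $\fl$ and has a point of slope $<1$.

\begin{lemma}\label{point}
Let $L/F_v$ be finite and let $\lambda=-\omega_i$, with $1\leq i<n$. Then $\cX$ has a point $x$ of slope $<1$ that is regular over $L$ and has weight $\lambda\psi$, with $\psi$ of finite order.
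\end{lemma}

\begin{proof}
By the theory of Newton polygons, $\cX$ has a point of weight $\kappa$ and slope $<1$ if and only if $|c_k(\kappa)|>|\varpi|^k$ for one of the coefficients in (E2). Fix $k$ such that this holds for some $\kappa$. The function $\psi\mapsto c_k(\lambda\psi)$ is a bounded power series on a component of $\cW$, and its Gauss norm exceeds $|\varpi|^k$.

Choose $u\in N_{L/F_v}(O_L^\times)$ of infinite order. For distinct $J,J'$ of the same cardinality, let $\gamma$ be the cocharacter $\sum_{j\in J}e_j-\sum_{j\in J'}e_j$. The function $\psi\mapsto\psi(\gamma(u))-1$ has Gauss norm $1$. Let $f$ be the product of $c_k(\lambda\psi)$ with all these functions. Its Gauss norm still exceeds $|\varpi|^k$.

The Gauss norm of a bounded power series over a $p$-adic field is the supremum of its absolute values at the points $(\zeta_1-1,\zeta_2-1,\dots)$, where the $\zeta_j$ are roots of unity of $p$-power order. One sees this by letting their orders tend to infinity one after the other. So $|f(\psi)|>|\varpi|^k$ for some $\psi$ of finite order. This gives a point of slope $<1$. It is regular over $L$ by \eqref{param}, because a nontrivial character of finite order is not algebraic.
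\end{proof}

\begin{proposition}\label{nonHT}
At such a point $x$, the Sen operator of $V_x$ at $\tau_0$ is not semisimple.
\end{proposition}

\begin{proof}
Choose $H$ and $\T$ as in (E1) around $x$. By \eqref{param}, $s_k(x)-s_{k+1}(x)$ equals $0$ for $k=i$ and $1$ otherwise. Let $A$ be the completed local ring of $\T\widehat\otimes\Cp$ at $x$. Under the Sen operator, $V\otimes A$ is the direct sum of eigenlines for the $s_k$ with $k\neq i,i+1$ and of a free module $V^{(2)}$ of rank two. The characteristic polynomial on $V^{(2)}$ is $(X-s_i)(X-s_{i+1})$.

We first show that the operator is triangular on $V^{(2)}$. Let $D$ be the $(\varphi,\Gamma)$-module of $V$ over $\T$. Near $x$, represent the cohomology of $(\wedge^iD)(\delta_{\leq i}^{-1})$ by a complex of free modules that is minimal at $x$. By Lemma \ref{tri}, its term of degree $0$ has rank one. The first differential vanishes at every point, since $H^0$ is nonzero at every point. As $\T$ is reduced, this differential is zero.

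So the saturated map of Lemma \ref{tri} extends to a map $\cR(\delta_{\leq i})\to\wedge^iD$ near $x$. On Sen modules it gives an eigenvector in $\wedge^i(V\otimes A)$, with eigenvalue $s_1+\dots+s_i$, that is nonzero at $x$. The generalized eigenspace containing it is the tensor product of $V^{(2)}$ with the first $i-1$ eigenlines. Hence in a suitable basis of $V^{(2)}$ the Sen operator is
$$\begin{pmatrix}s_i&b\\0&s_{i+1}\end{pmatrix},\qquad b\in A.$$

By Lemma \ref{typic} we have $H_x\otimes\Cp=V\otimes_\T H'_x$, where $H'_x$ is a nonzero $A$-module of finite length. The $s_k$ act on $H'_x$ by scalars, because they are functions of the weight. So $\Theta$ has exactly $n-1$ eigenvalues, and it is semisimple except possibly at $s_i(x)$. In particular the number $s_x$ of Theorem \ref{classicality} is one of these eigenvalues.

We have $U_\fl(x)=1$, so Corollary \ref{nosteinberg} excludes case (1) of that theorem. Case (2) then forces $s_x=s_i(x)$ and $bH'_x=H'_x$. Therefore $b$ is a unit.
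\end{proof}

\subsection{Parabolicity}

\begin{theorem}\label{main}
Assume \textnormal{(H1)} and \textnormal{(H2)}. Let $\cX$ be a family that is Steinberg at $\fl$ and has a point of slope $<1$. Let $S$ be the set of $j\in\{1,\dots,n-1\}$ such that $\val(U_j)=0$ on $\cX$. Then $\rho(I_v)$ and $\rho(G_v)$ have the same Zariski closure in $\PGL_n$, and it is conjugate to $P_S$.
\end{theorem}

\begin{proof}
Let $\cG$ be the identity component of the closure of $\rho(I_v)$. By Lemma \ref{torus} it has finitely many invariant subspaces. They are permuted by $G_v$, so they are all stable under $G_L$ for some finite extension $L/F_v$. We view the $\delta_k$ as characters of $L^\times$ through the norm.

Let $V'$ be an invariant subspace. Let $\mathcal U$ be an irreducible component of an affinoid open subset of $\cX$. By taking the closure of $V'$ in a Grassmannian, we get a proper surjective map $\mathcal U'\to\mathcal U$, with $\mathcal U'$ reduced and irreducible, over which $V'$ is a $G_L$-stable subbundle.

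For a point $y$ of $\mathcal U'$, intersect a triangulation of $D_y$ with the $(\varphi,\Gamma)$-module of $V'_y$. This shows that $\det V'_y$ is an algebraic multiple of $\delta_{I,y}$ for some set $I$ of cardinality $\dim V'$. There are countably many possible identities of this kind, and each defines a Zariski-closed set. So one of them holds on all of $\mathcal U'$.

At each embedding $\tau$ of $L$, the Sen weights of $V'$ form a subset of the $s_{k,\tau}$. The functions $s_{k,\tau}-s_{k+1,\tau}$ and $1$ are linearly independent. Comparing with the determinant, we find that this subset is indexed by $I$ and that the algebraic character is trivial. Thus
\begin{equation}\label{det}
\det V'=\delta_I.
\end{equation}
The ring $O(\cX)$ injects into $O(\mathcal U)$, so this identity does not depend on $\mathcal U$.

We claim that $I$ is an initial segment. Otherwise there is $i$ with $i\notin I$ and $i+1\in I$. Let $x$ be the point given by Lemma \ref{point} for $L$ and $i$. Take $\mathcal U$ through $x$ and choose a point of $\mathcal U'$ above $x$. Over $L$ we obtain a saturated submodule $D'\subset D_x$ with determinant $\cR(\delta_{I,x})$.

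Let $(D_k)$ be the triangulation of $D_x$ given by Lemma \ref{tri}, restricted to $L$. Let $I'$ be the set of $k$ such that $(D'\cap D_k)/(D'\cap D_{k-1})$ is nonzero. For $k\in I'$ this quotient is a submodule $\cR(\delta_{k,x}\prod\tau^{a_{k,\tau}})$ of $\cR(\delta_{k,x})$, with $a_{k,\tau}\geq0$. By \eqref{det} and regularity we have $I'=I$, and then all $a_{k,\tau}$ vanish.

So $D'\cap D_i=D'\cap D_{i-1}$, and $D'\cap D_{i+1}$ maps onto $D_{i+1}/D_i$. Hence the image of $D'\cap D_{i+1}$ splits the extension
$$0\to\cR(\delta_{i,x})\to D_{i+1}/D_{i-1}\to\cR(\delta_{i+1,x})\to0.$$
The only repeated Sen weight of $V_x$ at $\tau_0$ belongs to this subquotient. So the Sen operator of $V_x$ is semisimple, against Proposition \ref{nonHT}. This proves the claim.

Let $V'$ and $V''$ be invariant subspaces of dimensions $j\leq k$. The Sen weights of $V'+V''$ are distinct and lie among $s_1,\dots,s_k$, so $V'\subset V''$. Thus the invariant subspaces form a flag, and $\cG$ is its stabilizer. A parabolic subgroup is its own normalizer, so $\cG$ contains the image of $G_v$.

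It remains to find the dimensions in the flag. If $j$ is one of them, then $\delta_{\leq j}$ is a Galois character by \eqref{det}. Its values are units, so $j\in S$ by \eqref{param}.

Conversely let $j\in S$, and take $\mathcal U$ on which the slope is $<1$. The points $y$ regular over $F_v$ are Zariski-dense in $\mathcal U$. At each of them the $j$-th step of the triangulation of Lemma \ref{tri} has degree zero. It is therefore \'etale, and it gives a $G_v$-stable subspace of $V_y$ of dimension $j$. The existence of such a subspace is a closed condition, as Grassmannians are proper. So it holds at the generic point.
\end{proof}

\begin{corollary}
Under the hypotheses of Theorem \ref{main}, let $y$ be a point of $\cX$ outside a suitable proper Zariski-closed subset. Then the proper nonzero $I_v$-stable subspaces of $V_y\otimes\overline\Q_p$ form a single flag, whose set of dimensions is $S$. In particular this holds at a Zariski-dense set of classical points.
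\end{corollary}

\begin{proof}
By properness, every $V_y\otimes\overline\Q_p$ has a stable flag of type $S$. The linear span of $\rho_y(I_v)$ lies in the algebra stabilizing this flag. Equality of their dimensions is an open condition, and it holds generically by Theorem \ref{main}.
\end{proof}

\end{document}
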